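# Asymptotic stability of the BPS monopole under hedgehog perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the 't Hooft–Polyakov monopole, in the Bogomol'nyi–Prasad–Sommerfield limit, is asymptotically stable under small finite energy perturbations within the spherically symmetric hedgehog ansatz. The monopole carries infinitely many trapped modes. By means of a Darboux transformation we establish a Fermi Golden Rule for all of them, so no spectral hypothesis or numerical computation is needed. Perturbations outside the ansatz are not treated.

## 1. Introduction

We study the long time behaviour of solutions close to the 't Hooft–Polyakov monopole [tH, P] of the $SU(2)$ Yang–Mills–Higgs equations on $\mathbb R^{1+3}$. We work in the Bogomol'nyi–Prasad–Sommerfield (BPS) limit, where the Lagrangian is $-\frac14F^j_{\mu\nu}F^{j\mu\nu}+\frac12D_\mu\Psi^jD^\mu\Psi^j$ and $|\Psi|\to1$ at infinity. The hedgehog ansatz
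$$A_0=0,\qquad A^j_i=\epsilon_{jik}\frac{x^k}{r^2}\,(1-w(t,r)),\qquad \Psi^j=\frac{x^j}{r}\,\phi(t,r),\qquad r=|x|,$$
reduces the equations to
$$
w_{tt}-w_{rr}+\frac{w(w^2-1)}{r^2}+\phi^2w=0,\qquad 
\phi_{tt}-\phi_{rr}-\frac2r\phi_r+\frac{2w^2}{r^2}\phi=0. \tag{1.1}
$$
The monopole is the static solution found in [PS],
$$W(r)=\frac r{\sinh r},\qquad \Phi(r)=\coth r-\frac1r .$$
We write
$$w=W+a,\qquad \phi=\Phi+\frac{\sqrt2\,b}{r},\qquad u=(a,b),\qquad \mathbf u=(u,u_t).$$
The finite energy states with $w(0)=1$ and $\phi(\infty)=1$ correspond to $\mathbf u\in\mathcal H:=\mathcal V\times L^2((0,\infty),\mathbb R^2)$, where
$$\mathcal V=H^1_0(0,\infty)\times\dot H^1_0(0,\infty),\qquad \|u\|_{\mathcal V}^2=\int_0^\infty(|u_r|^2+a^2)\,dr .$$
By Hardy's inequality, $\|\mathbf u\|_{\mathcal H}^2\sim\int_0^\infty e(u)\,dr$, where
$$e(u):=|u_t|^2+|u_r|^2+a^2+r^{-2}|u|^2 .$$
Let $\langle r\rangle=(1+r^2)^{1/2}$. We prove the following.

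**Theorem 1.1.** *There exist $\delta_0,C>0$ with the following property. If $\delta:=\|\mathbf u(0)\|_{\mathcal H}<\delta_0$, then the solution of (1.1) is global, $\sup_t\|\mathbf u(t)\|_{\mathcal H}\le C\delta$,*
$$\int_{\mathbb R}\int_0^\infty\langle r\rangle^{-2}e(u)\,dr\,dt\le C\delta^2, \tag{1.2}$$
*and*
$$\lim_{t\to\pm\infty}\int_0^\rho e(u)(t,r)\,dr=0\quad\text{for every }\rho>0. \tag{1.3}$$
*Moreover, there are radial finite energy solutions $\phi_\pm$ of the free wave equation on $\mathbb R^{1+3}$ such that*
$$\lim_{t\to\pm\infty}\|\nabla_{t,x}(\phi-\Phi-\phi_\pm)(t)\|_{L^2(\mathbb R^3)}=0. \tag{1.4}$$
*Finally, $(A,\Psi)(t)$ converges to the monopole in $L^6$, that is,*
$$\lim_{t\to\pm\infty}\|r^{-1}u(t)\|_{L^6(\mathbb R^3)}=0. \tag{1.5}$$

**Remark 1.2.**

- Fodor and Rácz [FR1, FR2] solved (1.1) numerically. They saw the excited monopole enter a long-lived breathing state, with amplitude decaying like $t^{-5/6}$. Forgács and Volkov [FV] explained this, in the linear approximation, by an infinite sequence of resonances whose lifetimes tend to infinity. Russell and Schroers [RS] studied these resonances further. These works are numerical or formal. Theorem 1.1 proves the relaxation for the nonlinear equations and for all small data. In particular, there is no nontrivial time periodic solution of (1.1) near the monopole.
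- Global existence for the Yang–Mills–Higgs equations is due to Eardley and Moncrief [EM] and, in the monopole sector, to Burzlaff and O'Murchadha [BO]. Stuart [St] described the slow motion of BPS monopoles over long finite times. We know of no earlier asymptotic stability theorem for the monopole, in any class of perturbations.
- In lower dimensions much more is known. For kinks we refer to [KMM, KMMV, CM] and to the recent [CLY]. Lührmann, Palacios, Pusateri, Schlag and Shahshahani [LPPSS] have recently proved asymptotic stability for the degree-one vortex of the abelian Higgs model.
- The hypothesis of Theorem 1.1 is essentially invariant under time translation, so (1.3) cannot hold with a rate that is uniform in the data. We do not prove the rate $t^{-5/6}$ for localized data, and we do not describe the asymptotic profile of the massive field $a$. We also do not treat large data or positive Higgs self-coupling.

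Our starting point is the scheme of Cuccagna and Maeda [CM] for kinks with many internal modes, which builds on Kowalczyk, Martel, Muñoz and Van Den Bosch [KMM, KMMV]. In that scheme the modes are bounded in $L^2$ in time, without decay rates. Two virial estimates control the solution in terms of the modes. A Fermi Golden Rule (FGR) estimate, which expresses the leaking of energy into radiation as in Soffer and Weinstein [SW], controls the modes by a small multiple of the solution. Darboux transformations provide the required positivity.

We keep this structure, but the hypotheses of [CM] fail here. The potential has an attractive Coulomb tail, which survives the Darboux transformation and traps infinitely many modes. There is also a long range quadratic interaction with a massless field. Accordingly, we use the Darboux transformation to *prove* the FGR, which is an assumption in [CM]. We use the attraction itself as a source of positivity, through a virial multiplier that points inwards. We control the long range terms by integrating along light rays.

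Several auxiliary tools are classical. The weighted flux bound in Section 4 is in the spirit of Alinhac's ghost weight [Al]. The splitting in time frequency, and the reduction of an estimate to the absence of nonradiating modes, are standard in the theory of local energy decay; see [MST]. For threshold resolvent estimates with slowly decaying attractive potentials, see [FS].

We write $x\lesssim y$ if $x\le Cy$ with an absolute constant $C$. Dependence on parameters is shown by subscripts.

### 1.1. Trapped modes and Darboux transformation

In terms of $u$, system (1.1) reads
$$u_{tt}+Lu+N(u)=0,\qquad L=-\partial_r^2+V,\qquad V=\begin{pmatrix}V_1&V_3\\V_3&V_2\end{pmatrix}, \tag{1.6}$$
where
$$V_1=1-\frac{2\coth r}{r}+\frac4{\sinh^2r},\qquad V_2=\frac2{\sinh^2r},\qquad V_3=\frac{2\sqrt2\,\Phi}{\sinh r}.$$
The nonlinearity $N=(N_1,N_2)$ is given by
$$
\begin{aligned}
N_1&=Qa+\widetilde N,\qquad Q=\frac{2\sqrt2\,\Phi b}{r}+\frac{2b^2}{r^2},\qquad \widetilde N=\frac{3Wa^2+a^3+2Wb^2}{r^2},\\
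N_2&=\frac{\sqrt2\,\Phi a^2}{r}+\frac{4Wab+2a^2b}{r^2}.
\end{aligned}\tag{1.7}
$$
The matrix $V-2r^{-2}\mathrm{Id}$ is even and analytic near $r=0$.

The field $a$ has mass $1$ and the field $b$ is massless. Since $V_1\approx1-2/r$ for large $r$, the operator $-\partial_r^2+V_1$ has infinitely many eigenvalues $\omega_j^2\nearrow1$. Their eigenfunctions $a_j$ are the trapped modes. The entry $V_3$ couples them to the continuous spectrum of $b$.

Following Bogomol'nyi [B], set
$$\mathcal B(u):=\Big(w_r+\phi w,\ \frac1{\sqrt2}\Big(r\phi_r+\frac{w^2-1}r\Big)\Big)=\mathcal Au+\Big(\frac{\sqrt2\,ab}r,\frac{a^2}{\sqrt2\,r}\Big), \tag{1.8}$$
where
$$\mathcal A=\partial_r+M,\qquad M=\begin{pmatrix}\Phi&\sigma\\ \sigma&-1/r\end{pmatrix},\qquad\sigma=\frac{\sqrt2}{\sinh r}.$$
One checks that $V=M^2-M'$, that is, $L=\mathcal A^*\mathcal A$. The Darboux transform of $L$ is
$$L_D:=\mathcal A\mathcal A^*=-\partial_r^2+M^2+M'=-\partial_r^2+\begin{pmatrix}U_1&-\gamma\\-\gamma&U_2\end{pmatrix}, \tag{1.9}$$
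with
$$U_2=\frac2{r^2}+\frac2{\sinh^2r},\qquad U_1=U_2+1-\frac{2\coth r}r,\qquad\gamma=\frac{2\sqrt2}{r\sinh r}.$$
It satisfies $\mathcal AL=L_D\mathcal A$. This factorization is the radial part of a known supersymmetry of the BPS monopole; see [BT, RS].

### 1.2. The Fermi Golden Rule

If $V_3$ is treated as small, the damping rate of the $j$-th trapped mode is proportional to the square of
$$\int_0^\infty(\coth r\,\sin\omega_jr-\omega_j\cos\omega_jr)\,V_3\,a_j\,dr,$$
see [FV, formula (13)]. In fact $V_3$ is not small, and we need a statement that stays valid as $\omega_j\to1$. For $\omega\in\mathbb R$ and $0<\rho\le\infty$ set
$$\|u\|_{\omega,\rho}^2:=\int_0^\rho\Big[\langle r\rangle^{-2}\big(|u'|^2+|a|^2+r^{-2}|u|^2\big)+e^{r/2}\big(|b'|^2+\omega^2|b|^2\big)\Big]dr .$$
Finiteness of $\|u\|_{\omega,\infty}$ means that $b$ carries no radiation. It does not require $a$ to decay.

**Proposition 1.3 (Fermi Golden Rule).** *Let $\omega^2\le2$. If $Lu=\omega^2u$ on $(0,\infty)$ and $\|u\|_{\omega,\infty}<\infty$, then $u=0$.*

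Thus no trapped mode survives as an embedded eigenvalue, and the coupling does not degenerate at the threshold $\omega^2=1$. The proof, in Section 8, works with $L_D$ instead of $L$.

## 2. Energy identity and orbital stability

We will often use the bounds $\|a\|_{L^\infty}\lesssim\|u\|_{\mathcal V}$, $\|u/r\|_{L^2}\le2\|u\|_{\mathcal V}$ and $|u(r)|\le r^{1/2}\|u\|_{\mathcal V}$.

**Lemma 2.1.** *For $\mathbf u(0)\in\mathcal H$ there is an interval $J\ni0$, depending only on $\|\mathbf u(0)\|_{\mathcal H}$, on which (1.6) has a unique solution with $\mathbf u\in C(J,\mathcal H)$ and $u/r\in L^4(J\times(0,\infty))$. If $\Theta\in C^1(J\times[0,\infty))$ is bounded with bounded derivatives, then*
$$\frac d{dt}\int\Theta\,(|u_t|^2+|\mathcal B(u)|^2)\,dr=\int\Big[\Theta_t\,(|u_t|^2+|\mathcal B(u)|^2)-2\Theta_r\,u_t\cdot\mathcal B(u)\Big]dr. \tag{2.1}$$

*Proof.* The map $u\mapsto r^{-2}u$ conjugates $-\partial_r^2+2r^{-2}$ to $-\Delta$ on radial functions in $\mathbb R^5$. Hence the energy estimate and the $L^4(\mathbb R^{1+5})$ Strichartz estimate [Str] give, for solutions of $u_{tt}-u_{rr}+2r^{-2}u=G$,
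$$\|(u_r,u_t)\|_{L^\infty L^2}+\|u/r\|_{L^4L^4}\lesssim\|(u_r,u_t)(0)\|_{L^2}+\|G\|_{L^1L^2}.$$
Also $\|a(t)\|_{L^2}\le\|a(0)\|_{L^2}+|t|\,\|a_t\|_{L^\infty L^2}$.

In our case $G=-(V-2r^{-2})u-N(u)$. This is a sum, with bounded coefficients, of terms of the types $a$, $u/r$, $a(u/r)$, $(u/r)^2$ and $a(u/r)^2$. So for $|J|\le1$ the map $u\mapsto G\in L^1L^2$ is Lipschitz on bounded subsets of the solution space, with constant $O(|J|^{1/2})$. The contraction principle gives existence and uniqueness.

Let $M[u]$ be the symmetric matrix obtained from $M$ by replacing $\Phi$ with $\phi$ and $\sigma$ with $\sqrt2w/r$. Then
$$\partial_t\mathcal B(u)=(\partial_r+M[u])u_t,\qquad Lu+N(u)=(-\partial_r+M[u])\mathcal B(u).$$
Therefore every smooth $u$ satisfies
$$\partial_t(|u_t|^2+|\mathcal B|^2)=2\partial_r(u_t\cdot\mathcal B)+2u_t\cdot(u_{tt}+Lu+N(u)).$$
Approximate the data and $G$ by smooth compactly supported functions and solve the linear equation. The resulting functions are smooth, are $O(r^2)$ at the origin, and converge to $u$ in the solution space. For them $u_{tt}+Lu+N(u)\to0$ in $L^1L^2$. Passing to the limit gives (2.1). ∎

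**Lemma 2.2.** *If $\mathcal Au=0$ and $|u|\lesssim\langle r\rangle^{1/2}$, then $u=0$; the growth condition at infinity is needed only for $b$. Moreover, $\|\mathcal Au\|_{L^2}\sim\|u\|_{\mathcal V}$ for $u\in\mathcal V$.*

*Proof.* The pairs $(w,\phi)=(W(\lambda r),\lambda\Phi(\lambda r))$ satisfy $\mathcal B=0$. Differentiating at $\lambda=1$ shows that $u_*=(rW',r(r\Phi)'/\sqrt2)$ solves $\mathcal Au_*=0$.

If $\mathcal Au=0$, Liouville's formula gives $\det(u,u_*)=c\,rW$ for a constant $c$. Since $u_*=O(r^2)$ at the origin, $c=0$, so $u$ is a constant multiple of $u_*$. The second component of $u_*$ grows like $r$, hence $u=0$.

For $u\in\mathcal V$ we have, by density,
$$\|\mathcal Au\|_{L^2}^2=\|u\|_{\mathcal V}^2+\int V_2|u|^2+\int\big[(V_1-V_2-1)a^2+2V_3ab\big].$$
This gives the upper bound. Since $V_1-V_2-1=O(\langle r\rangle^{-1})$ and $V_3=O(e^{-r})$, the last integral is weakly sequentially continuous on $\mathcal V$. Suppose $\|u_j\|_{\mathcal V}=1$ and $\mathcal Au_j\to0$. By the first part, $u_j\rightharpoonup0$. Then $\liminf\|\mathcal Au_j\|_{L^2}\ge1$, a contradiction. ∎

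**Proposition 2.3 (Orbital stability).** *For small $\delta$ the solution is global and $\sup_t\|\mathbf u(t)\|_{\mathcal H}\lesssim\delta$.*

*Proof.* By (2.1), $\|u_t\|_{L^2}^2+\|\mathcal B(u)\|_{L^2}^2$ is conserved. By (1.8) and Lemma 2.2, it is comparable to $\|\mathbf u\|_{\mathcal H}^2$ as long as the latter is small. The claim follows by continuity. ∎

From now on $\delta$ is small. Then $|a|\lesssim\delta$ and $|u|\lesssim\delta r^{1/2}$, and (1.7) gives
$$r|N(u)|\le C_\rho\,\delta\,|u|/r\qquad\text{for }r\le\rho. \tag{2.2}$$
For $r\ge1$ we have
$$|Q|\lesssim\frac{|b|}r,\qquad r|Q_t|\lesssim|b_t|,\qquad r|Q_r|\lesssim|b_r|+\frac{|b|}r,\qquad r|\widetilde N|\lesssim\delta\Big(\frac{|a|}r+\frac{|b|}{r^2}\Big). \tag{2.3}$$
Also for $r\ge1$, the function $F:=b_{tt}-b_{rr}=-V_2b-V_3a-N_2$ satisfies
$$|F|\lesssim\frac{a^2}r+e^{-r}|u|. \tag{2.4}$$

## 3. Main estimates and proof of Theorem 1.1

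Let $I=[-T,T]$ with $T\ge2$. All constants below are independent of $T$ and $\delta$. Set
$$X_R^2:=\int_I\int_R^\infty\langle r\rangle^{-2}e(u)\,dr\,dt,\qquad X:=X_0,\qquad\eta:=\delta+\delta^{1/2}X .$$
By Proposition 2.3, $X<\infty$.

Take $\theta\in C_c^\infty((-T,T),[0,1])$ with $\theta=1$ on $[-T+1,T-1]$ and $|\theta'|+|\theta''|\lesssim1$. Put $\tilde u=(\tilde a,\tilde b)=\theta u$. Replacing $u$ by $\tilde u$ changes $X_R$ by $O(\delta)$. We have
$$\tilde u_{tt}+L\tilde u=g:=-\theta N(u)+2\theta'u_t+\theta''u, \tag{3.1}$$
and, by (2.2),
$$\|rg\|_{L^2(\mathbb R\times(0,\rho))}\le C_\rho\,\eta. \tag{3.2}$$

Fix an even $\chi\in C_c^\infty(\mathbb R,[0,1])$ with $\chi(\omega)=1$ for $\omega^2\le3/2$ and $\chi(\omega)=0$ for $\omega^2\ge2$. Define the Fourier multipliers in time
$$\Pi_{\rm lo}=\chi(D_t),\qquad\Pi_{\rm hi}=1-\Pi_{\rm lo}.$$
The role of the discrete modes of [CM] is played by
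$$Z_R^2:=\int_{\mathbb R}\|\Pi_{\rm lo}\tilde u(t)\|^2_{H^1(1,R)}\,dt .$$
Finally, for a function $h(t,r)$ we measure its integrals along light rays by
$$\mathcal N_R(h)^2:=\sum_\pm\int_{\mathbb R}\Big(\int_{\{r\ge R,\ \tau\mp r\in I\}}|h(\tau\mp r,r)|\,dr\Big)^2d\tau .$$

The first estimate says that the Higgs radiation through a large sphere is small compared with $X$.

**Proposition 3.1 (Radiation estimate).** *For $R\ge1$ we have*
$$\mathcal N_R(F)\lesssim\delta X+e^{-R/2}X_R. \tag{3.3}$$
*Furthermore, there are functions $G_\pm$, depending on $R$, such that*
$$|b_t\pm b_r|\le G_\pm(t\pm r)\ \text{ a.e. on }I\times(R,\infty),\qquad\|G_\pm\|_{L^2(\mathbb R)}\lesssim\eta+e^{-R/2}X_R. \tag{3.4}$$

Next come two virial estimates, one far from the monopole and one in its core.

**Proposition 3.2 (1st virial estimate).** *There is an absolute constant $R\ge2$ such that $X_R\lesssim\eta+Z_R$.*

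**Proposition 3.3 (2nd virial estimate).** *For every $R\ge2$ we have $X\le C_R(\eta+X_R)$.*

The argument is closed by a quantitative form of Proposition 1.3.

**Proposition 3.4 (FGR estimate).** *For every $R\ge2$ and $\mu>0$ we have $Z_R\le\mu X+C_{R,\mu}\,\eta$.*

### 3.1. Proof of Theorem 1.1 assuming Propositions 3.1–3.4

*Proof of (1.2).* Fix $R$ as in Proposition 3.2. Propositions 3.2 and 3.3 give $X\le C_1(\eta+Z_R)$. Proposition 3.4 with $\mu=1/(2C_1)$ then gives $X\lesssim\delta+\delta^{1/2}X$. For small $\delta_0$ this implies $X\lesssim\delta$, and we let $T\to\infty$.

*Proof of (1.3).* Let
$$\ell(t)=\int\Big[\langle r\rangle^{-2}(|u_t|^2+|\mathcal B(u)|^2)+\langle r\rangle^{-4}|u|^2\Big]dr .$$
Since $|\mathcal B(u)|^2\lesssim e(u)$, identity (2.1) gives $\ell+|\ell'|\lesssim\int\langle r\rangle^{-2}e(u)\,dr$. By (1.2), $\ell$ and $\ell'$ are integrable, so $\ell(t)\to0$ as $t\to\pm\infty$.

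Let $\xi\in C_c^\infty([0,\infty))$ equal $1$ on $[0,\rho]$. By Lemma 2.2 and (1.8),
$$\|\xi u\|_{\mathcal V}\lesssim\|\xi\mathcal B(u)\|_{L^2}+\|\xi'u\|_{L^2}+\delta\|\xi u\|_{\mathcal V}.$$
Hence $\|\xi u(t)\|_{\mathcal V}^2\le C_\rho\ell(t)$, and (1.3) follows.

*Proof of (1.4).* By time reversal it suffices to consider $t\to+\infty$. Let $\zeta$ be smooth, with $\zeta=0$ for $r\le1$ and $\zeta=1$ for $r\ge2$. Put $y_\pm=\zeta(b_t\pm b_r)$, extended by zero to all $r\in\mathbb R$. Then
$$(\partial_t\mp\partial_r)y_\pm=\zeta F\mp\zeta'(b_t\pm b_r).$$
By (3.3) and (1.2), the right hand side has finite $\mathcal N_1$ norm with $I=\mathbb R$. By dominated convergence, $y_-(t,t-\tau)$ and $y_+(t,\tau-t)$ therefore converge in $L^2(d\tau)$ as $t\to+\infty$. Call the first limit $Y$. The second is zero, because $y_+(t,\tau-t)=0$ for $\tau<t$.

Set $b^+(t,r)=-\frac12\int_{t-r}^{t+r}Y$. Then $b^+_t-b^+_r=Y(t-r)$, while $b^+_t+b^+_r=-Y(t+r)$ tends to $0$ in $L^2(0,\infty)$. Together with (1.3), this gives
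$$\|\partial_{t,r}(b-b^+)(t)\|_{L^2(0,\infty)}\to0.$$
This is (1.4) with $\phi_+=\sqrt2\,b^+/r$.

*Proof of (1.5).* Free waves of finite energy tend to zero in $L^6(\mathbb R^3)$. So the claim for $b$ follows from (1.4) and Sobolev's inequality. For $a$, and any $\rho>0$,
$$\int_0^\infty a^6r^{-4}\,dr\lesssim\delta^4\int_0^\rho a^2r^{-2}\,dr+\delta^6\rho^{-4},$$
and we conclude by (1.3). ∎

## 4. Estimates along light rays

**Lemma 4.1.** *For every $\tau\in\mathbb R$,*
$$\int_{\{r\ge1,\ \tau\mp r\in I\}}a^2(\tau\mp r,r)\,dr\lesssim\delta^2. \tag{4.1}$$

*Proof.* Let $0\le h\in C_c^\infty(\mathbb R)$ with $\int h=1$. Identity (2.1) with $\Theta=\int_{-\infty}^{t\pm r}h$ gives
$$\int_I\int_0^\infty h(t\pm r)\,|\mathcal B(u)\mp u_t|^2\,dr\,dt\lesssim\delta^2 .$$
The first component of $\mathcal B(u)\mp u_t$ is
$$P=(\partial_r\mp\partial_t)a+\phi a+\sigma b.$$
Multiply this by $h(t\pm r)a$ and integrate over $I\times(1,\infty)$. Since $\partial_r\mp\partial_t$ annihilates $h(t\pm r)$,
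$$\iint h\phi a^2=\iint haP-\iint h\sigma ab-\frac12\iint(\partial_r\mp\partial_t)(ha^2).$$
The last integral consists of three boundary terms, each bounded by $\|a\|^2_{L^\infty}\lesssim\delta^2$. The preceding one is $O(\delta^2)$, because $|\sigma ab|\lesssim\delta^2r^{1/2}e^{-r}$. For $r\ge1$ we have $\phi\ge\Phi(1)-C\delta\ge1/4$. By Cauchy–Schwarz we obtain $\iint ha^2\lesssim\delta^2$. Since $a$ is continuous, (4.1) follows by concentrating $h$ at $\tau$. ∎

*Proof of Proposition 3.1.* On each light ray, (2.4), (4.1) and Cauchy–Schwarz give
$$\int_{r\ge R}|F|\,dr\lesssim\delta\Big(\int_{r\ge R}\frac{a^2}{r^2}\,dr\Big)^{1/2}+e^{-R/2}\Big(\int_{r\ge R}\frac{|u|^2}{r^4}\,dr\Big)^{1/2}.$$
Squaring and integrating in $\tau$ proves (3.3).

Next we integrate $(\partial_t\mp\partial_r)(b_t\pm b_r)=F$ along the ray $t\pm r=\tau$. We do so in the direction of *increasing* $r$, until the ray reaches $t=\mp T$. This gives the pointwise bound in (3.4) with
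$$G_\pm(\tau)=|(b_t\pm b_r)(\mp T,T\pm\tau)|\,\mathbf 1_{T\pm\tau>0}+\int_{\{r\ge R,\ \tau\mp r\in I\}}|F(\tau\mp r,r)|\,dr .$$
The first term is $O(\delta)$ in $L^2$, and the second is bounded by (3.3). ∎

The next lemma will control the long range term $Qa$. Let $\Lambda=(|b_t|+|b_r|)\mathbf 1_{t\in I}$.

**Lemma 4.2.** *Uniformly in $s\in\mathbb R$,*
$$\|\Lambda(t+s,r)\,\tilde a(t,r)\|_{L^2(\mathbb R\times(1,\infty))}+\|r^{-1}b\,\tilde a\|_{L^2(\mathbb R\times(1,\infty))}\lesssim\delta(\delta+X).$$

*Proof.* By (4.1) and Fubini's theorem, every $G\in L^2(\mathbb R)$ satisfies
$$\|G(t\pm r)\,\tilde a\|_{L^2(\mathbb R\times(1,\infty))}\lesssim\delta\|G\|_{L^2}. \tag{4.2}$$
Take $G_\pm$ from (3.4) with $R=1$, so that $\|G_\pm\|_{L^2}\lesssim\delta+X$. Applying (4.2) to $G_\pm(\cdot+s)$ bounds the first term.

Let $G_\pm^*$ be the Hardy–Littlewood maximal functions of $G_\pm$. For $t\in I$ and $r\ge1$,
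$$\frac{|b(t,r)|}r\le|b(t,1)|+\frac1r\int_1^r|b_r(t,r')|\,dr'\lesssim|b(t,1)|+G_+^*(t+r)+G_-^*(t-r).$$
For the last two terms we use (4.2) and the maximal theorem. For the first we use $\|b(\cdot,1)\|_{L^2(I)}\lesssim X$ and $\|a\|_{L^\infty L^2}\lesssim\delta$. ∎

## 5. First virial estimate, far from the monopole

**Lemma 5.1.** *Let $J=(r_1,r_2)$ with $0<r_1<r_2\le\infty$. Let $P(r)$ be scalar or a symmetric matrix, with $P$ and $P'$ bounded on $J$. Suppose that $y\in H^1(\mathbb R\times J)$ and $h:=y_{tt}-y_{rr}+Py\in L^2(\mathbb R\times J)$. If $f(r)$ is bounded, Lipschitz and zero at the finite endpoints of $J$, then*
$$\iint\Big[f'(|y_t|^2+|y_r|^2)-y\cdot(fP)'y\Big]=2\iint f\,y_r\cdot h. \tag{5.1}$$

*Proof.* After mollification in $t$, the equation shows that $y\in H^2$. Then (5.1) follows by integration by parts. Both sides converge when the mollification is removed. ∎

We apply this to the massive field alone, after localizing it in time frequency.

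**Lemma 5.2.** *Let $\Pi\in\{\Pi_{\rm lo},\Pi_{\rm hi}\}$, $\alpha=\Pi\tilde a$ and $\beta=\Pi\tilde b$. Let $f$ be Lipschitz and zero for $r\le1$, with $|f|+r^2|f'|\le K$. Then*
$$\Big|\iint\Big[f'(\alpha_t^2+\alpha_r^2)-(fV_1)'\alpha^2+2fV_3\beta\alpha_r\Big]\Big|\lesssim K\eta^2 .$$

*Proof.* All norms in this proof are over $\mathbb R\times(1,\infty)$. By (3.1), Lemma 5.1 and the self-adjointness of $\Pi$, the integral equals
$$2\iint f\,(\Pi^2\tilde a_r)\,\big(2\theta'a_t+\theta''a-\theta\widetilde N-Q\tilde a\big).$$
The operator $\Pi^2$ is convolution in time with an even real measure $k$ such that $\int(1+|s|)\,|k|(ds)\lesssim1$.

We have $\|\Pi^2\tilde a_r\|_{L^\infty L^2}\lesssim\delta$ and $\|2\theta'a_t+\theta''a\|_{L^1L^2}\lesssim\delta$. So the first two terms contribute $O(K\delta^2)$. By (2.3), the third contributes at most
$$CK\|r^{-1}\tilde a_r\|_{L^2}\|r\theta\widetilde N\|_{L^2}\lesssim K\delta X^2.$$

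Since $k$ is even, the last term equals $-\int(S(s)+S(-s))\,k(ds)$, where
$$S(s)=\iint f\,Q(t)\,\tilde a(t)\,\tilde a_r(t+s)\,dr\,dt .$$
We translate time in $S(-s)$ and integrate by parts in $r$. This gives
$$S(s)+S(-s)=-\iint(fQ)_r(t)\,\tilde a(t)\,\tilde a(t+s)+\iint f\,\big(Q(t+s)-Q(t)\big)\,\tilde a(t+s)\,\tilde a_r(t).$$
Both integrands vanish unless $t$ and $t+s$ lie in $I$. In that case (2.3) gives
$$|(fQ)_r(t)|\lesssim\frac Kr\Big(\Lambda(t)+\frac{|b(t)|}r\Big),\qquad|Q(t+s)-Q(t)|\lesssim\frac1r\Big|\int_0^s\Lambda(t+s')\,ds'\Big| .$$
Hence, by Cauchy–Schwarz and Lemma 4.2,
$$|S(s)+S(-s)|\lesssim K\delta(\delta+X)\big(\|r^{-1}\tilde a\|_{L^2}+|s|\,\|r^{-1}\tilde a_r\|_{L^2}\big)\lesssim K(1+|s|)\,\eta^2 .$$
Integration against $|k|$ completes the proof. ∎

*Proof of Proposition 3.2.* Take $R\ge24$ so large that
$$0\le V_1\le1\quad\text{and}\quad\tfrac32\le r^2V_1'\le3\qquad\text{for }r\ge R.$$
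Both multipliers used below satisfy $|f|\le2$. For $r\ge R$ we have $|V_3|\lesssim e^{-R/2}r^{-3}$, and therefore
$$\iint_{r>R}|fV_3\beta\alpha_r|\lesssim e^{-R/2}X_R^2. \tag{5.2}$$

*High frequencies.* Let $\alpha=\Pi_{\rm hi}\tilde a$ and $f=(R^{-1}-r^{-1})_+$. For $r>R$,
$$f'=r^{-2},\qquad(fV_1)'\le(1+3/R)\,r^{-2}\le\tfrac98r^{-2}.$$
By Plancherel, $\int\alpha_t^2\,dt\ge\frac32\int\alpha^2\,dt$. Hence $\int(\alpha_t^2-\frac98\alpha^2)\,dt\ge\frac18\int(\alpha_t^2+\alpha^2)\,dt$. Lemma 5.2 and (5.2) give
$$\iint_{r>R}r^{-2}(\alpha_t^2+\alpha_r^2+\alpha^2)\lesssim\eta^2+e^{-R/2}X_R^2. \tag{5.3}$$

*Low frequencies.* Let $\alpha=\Pi_{\rm lo}\tilde a$. We now take a negative multiplier: $f=0$ for $r\le R-1$, $f=-1-r^{-1}$ for $r\ge R$, and $f$ affine in between. For $r>R$,
$$f'=r^{-2},\qquad-(fV_1)'=-r^{-2}V_1+(1+r^{-1})V_1'\ge\tfrac12r^{-2}.$$
Here the Coulomb attraction has the favourable sign. Since $\int\alpha_t^2\,dt\le2\int\alpha^2\,dt$, the region $R-1<r<R$ contributes $O(Z_R^2)$ to the integral in Lemma 5.2. Thus
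$$\iint_{r>R}r^{-2}(\alpha_t^2+\alpha_r^2+\alpha^2)\lesssim R^2\eta^2+Z_R^2+e^{-R/2}X_R^2. \tag{5.4}$$

*The Higgs field.* By (3.4), for a.e. $r\ge R$,
$$\int_I(b_t^2+b_r^2)(t,r)\,dt\lesssim\eta^2+e^{-R}X_R^2. \tag{5.5}$$
This bounds the contribution of $b_t$ and $b_r$ to $X_R^2$. For the undifferentiated term we use Hardy's inequality,
$$\int_R^\infty r^{-4}b^2\,dr\lesssim b(t,R)^2+\int_R^\infty r^{-2}b_r^2\,dr .$$
The trace inequality gives $\|\Pi_{\rm lo}\tilde b(\cdot,R)\|_{L^2}\lesssim Z_R$. For a.e. $r>R$,
$$\|\Pi_{\rm hi}\tilde b(\cdot,r)\|_{L^2}\le\|\tilde b_t(\cdot,r)\|_{L^2}\lesssim\|b_t(\cdot,r)\|_{L^2(I)}+\delta r^{1/2}.$$
The left hand side is continuous in $r$, so we can use (5.5) and let $r\downarrow R$. Also $\|(1-\theta)b(\cdot,R)\|_{L^2(I)}\lesssim\delta R^{1/2}$. We obtain
$$\int_I\int_R^\infty r^{-4}b^2\lesssim R\eta^2+Z_R^2+e^{-R}X_R^2. \tag{5.6}$$

Together, (5.3)–(5.6) give
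$$X_R^2\lesssim R^2\eta^2+Z_R^2+e^{-R/2}X_R^2,$$
with a constant independent of $R$. We fix $R$ large enough to absorb the last term. ∎

## 6. Second virial estimate, in the core

*Proof of Proposition 3.3.* Near the origin $-(rV)'=2r^{-2}\mathrm{Id}+O(1)$. So we can fix $r_0\in(0,1)$ such that $-(rV)'\ge r^{-2}\mathrm{Id}$ on $(0,r_0]$. Let
$$\mathcal S(r)=\int_{\mathbb R}(|\tilde u_t|^2+|\tilde u_r|^2+|\tilde u|^2)(t,r)\,dt .$$
Applied to (3.1) with arbitrary $f\in C_c^\infty(0,\infty)$, Lemma 5.1 says that
$$\mathcal S'=2\int_{\mathbb R}\tilde u_r\cdot\big((V+\mathrm{Id})\tilde u-g\big)\,dt$$
in the sense of distributions. Hence $|\mathcal S'|\lesssim\mathcal S+\|g(\cdot,r)\|_{L^2}^2$ for $r\ge r_0$. Gronwall's inequality and (3.2) give
$$\sup_{[r_0,R+1]}\mathcal S\le C_R\Big(\int_R^{R+1}\mathcal S\,dr+\eta^2\Big)\le C_R(X_R^2+\eta^2). \tag{6.1}$$

Next let $f=\min\{r,(2r_0-r)_+\}$. Identity (5.1), with $y=\tilde u$ and $P=V$, holds for this $f$ too. To see this, apply it to $f(r)\zeta(r/\varepsilon)$, with $\zeta$ as in Section 3.1, and let $\varepsilon\to0$. Near the origin the integrands are dominated by a multiple of $e(\tilde u)+r^2|g|^2$, which is integrable.

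Using the choice of $r_0$, Young's inequality and (3.2), we find
$$\iint_{r<r_0}\big(|\tilde u_t|^2+|\tilde u_r|^2+r^{-2}|\tilde u|^2\big)\lesssim\int_{r_0}^{2r_0}\mathcal S\,dr+\eta^2 .$$
This and (6.1) prove the proposition. ∎

## 7. Proof of Proposition 3.4

We assume Proposition 1.3, which is proved in the next section.

**Lemma 7.1.** *For $R\ge2$ and $\nu>0$ there are $\rho>R$ and $K>0$ such that, for all $\omega^2\le2$ and all $u\in H^2_{\rm loc}((0,\rho),\mathbb C^2)$,*
$$\|u\|^2_{H^1(1,R)}\le\nu\|u\|_{\omega,\rho}^2+K\int_0^\rho r^2|(L-\omega^2)u|^2\,dr .$$

*Proof.* Otherwise the inequality fails with $\rho=K=j$ for every large integer $j$. So there are $\omega_j$ and $u_j$ with
$$\|u_j\|_{H^1(1,R)}=1,\qquad\|u_j\|^2_{\omega_j,j}\le\nu^{-1},\qquad\int_0^jr^2|(L-\omega_j^2)u_j|^2\,dr\le j^{-1}.$$
The sequence $u_j$ is bounded in $H^2$ on every compact subset of $(0,\infty)$. Along a subsequence, $\omega_j\to\omega$ and $u_j\to u$ in $H^1_{\rm loc}(0,\infty)$. Then $Lu=\omega^2u$ and $\|u\|_{H^1(1,R)}=1$. By Fatou's lemma, $\|u\|_{\omega,\infty}<\infty$. This contradicts Proposition 1.3. ∎

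*Proof of Proposition 3.4.* Let $\hat u(\omega,r)$ be the unitary Fourier transform of $\tilde u$ in time. By (3.1), $(L-\omega^2)\hat u=\hat g$ for a.e. $\omega$. We integrate Lemma 7.1 over $\omega^2\le2$ and use (3.2). This gives
$$Z_R^2\le\nu\int_{\mathbb R}\|\hat u(\omega)\|^2_{\omega,\rho}\,d\omega+C_{R,\nu}\,\eta^2 .$$
By Plancherel,
$$\int_{\mathbb R}\|\hat u(\omega)\|^2_{\omega,\rho}\,d\omega\lesssim X^2+C_\rho\delta^2+\int_1^\rho e^{r/2}\int_I(b_t^2+b_r^2)\,dt\,dr .$$
Apply (3.4) with the integer part of $r$ in place of $R$. For a.e. $r\ge1$, the inner integral is then $\lesssim\eta^2+e^{-r}X^2$.

Since $e^{-r/2}$ is integrable, the right hand side is at most $C_2X^2+C_\rho\eta^2$, where $C_2$ *does not depend on* $\rho$. It remains to choose $\nu=\mu^2/C_2$. ∎

## 8. Proof of Proposition 1.3: the Fermi Golden Rule

We may assume that $u$ is real and $\omega\ge0$. Set $E=\omega^2$ and $v=(p,q):=\mathcal Au$. Then
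$$v'=Mv-Eu, \tag{8.1}$$
and $L_Dv=Ev$. By (1.9), the latter reads
$$-p''+(U_1-E)p=\gamma q,\qquad-q''+(U_2-E)q=\gamma p. \tag{8.2}$$

The origin is a regular singular point of $Lu=Eu$, with exponents $2$ and $-1$, each double. Since $u/r\in L^2(0,1)$, the function $r^{-2}u$ is even and analytic near $0$. Hence $p$ and $q$ are odd and analytic near $0$.

At infinity, the hypothesis and the equation give $a/r\in H^2(1,\infty)$. So $a,a'=O(r)$. The function $b$ is bounded, because $b'$ is integrable. Therefore
$$\big(e^{-i\omega r}(b'+i\omega b)\big)'=e^{-i\omega r}(V_2b+V_3a)=O(re^{-r}).$$
Since $b'+i\omega b\in L^2$, it follows that $b',\omega b=O(re^{-r})$. If $E>0$ we deduce, using (8.1) and (8.2), that
$$p,\,p'=O(r),\qquad q,\,q',\,q''=O(re^{-r})\qquad\text{as }r\to\infty. \tag{8.3}$$

It suffices to prove that $v=0$. Indeed, $u=0$ then follows from (8.1) if $E>0$, and from Lemma 2.2 if $E=0$.

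### 8.1. The case $E=0$

Here $p=O(r)$ and $q=b'-b/r+\sigma a=O(1/r)$ at infinity. By (8.1) and $W'=-\Phi W$, we have $(Wp)'=W\sigma q$. Integrating from infinity gives $p=O(e^{-r})$. So $u\cdot v$ tends to zero at both $0$ and $\infty$. Since $(u\cdot v)'=|v|^2$, we get $v=0$.

### 8.2. The case $0<E\le3/4$

Suppose that $v\ne0$, and let $\kappa=\sqrt{1-E}$. We first determine the signs of $p$ and $q$ for large $r$.

We use Levinson's theorem [CL, Chapter 3, Theorem 8.1] in the following form. Consider $Y'=(B_0+r^{-1}B_1+B_2(r))Y$, where $B_0$ has simple eigenvalues and $B_2$ is integrable at infinity. Let $\lambda_j(r)$ be the eigenvalues of $B_0+r^{-1}B_1$. Assume that each $\operatorname{Re}(\lambda_j-\lambda_k)$ is either zero for large $r$ or bounded away from zero. Then there is a basis of solutions $(e_j+o(1))\exp\int^r\lambda_j$, where the $e_j$ are eigenvectors of $B_0$.

For $Y=(p,p',q,q')$, the eigenvalues are $\pm\sqrt{\kappa^2-2/r}$ and $\pm i\omega$. The limiting eigenvectors are $(1,\pm\kappa,0,0)$ and $(0,0,1,\pm i\omega)$. By (8.3), $Y$ is a multiple of the exponentially decaying solution. After a change of sign, $p>0$ for large $r$ and $p'/p\to-\kappa$.

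Put $y=-q$ and $h=\gamma p$. Then $h'/h\to-(1+\kappa)$ and
$$y''+(E-U_2)y=h. \tag{8.4}$$
By (8.3),
$$y(r)=\int_0^\infty\frac{\sin\omega x}{\omega}\,(h+U_2y)(r+x)\,dx .$$
Since $U_2$ is integrable at infinity, this gives $\sup_{[r,\infty)}|y|=O(h(r))$. By dominated convergence it then gives
$$\frac{y(r)}{h(r)}\to\int_0^\infty\frac{\sin\omega x}\omega\,e^{-(1+\kappa)x}\,dx=\frac1{(1+\kappa)^2+E}>0 .$$
So there is a smallest $r_1\ge0$ such that $p>0$ and $y>0$ on $(r_1,\infty)$.

We compare $p$ with the hydrogen eigenfunction $\psi=r^2e^{-r/2}$. We have
$$U_1-E-\frac{\psi''}\psi=\Big(\frac34-E\Big)+\frac{2(r-e^{-r}\sinh r)}{r\sinh^2r}>0 .$$
Hence on $(r_1,\infty)$ the Wronskian $D=p'\psi-p\psi'$ satisfies
$$D'=\Big(U_1-E-\frac{\psi''}\psi\Big)p\psi+\gamma y\psi>0 .$$
Since $D(0)=D(\infty)=0$, we must have $r_1>0$. Moreover $D<0$ on $[r_1,\infty)$, so $p/\psi$ is decreasing there. In particular $p(r_1)>0$, which forces $y(r_1)=0$. It also follows that $h=2\sqrt2\,We^{-r/2}\,p/\psi$ is decreasing on $(r_1,\infty)$.

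Finally, consider
$$\Gamma=y'^2+(E-U_2)y^2-2hy .$$
By (8.4), $\Gamma'=-U_2'y^2-2h'y>0$ on $(r_1,\infty)$. But $\Gamma(r_1)=y'(r_1)^2\ge0$ and $\Gamma(\infty)=0$. This is a contradiction.

### 8.3. The case $3/4\le E\le2$

We derive an exact identity for $q$. All boundary terms below vanish, by (8.3) and because $p$ and $q$ are odd and analytic at $0$. Put
$$m=r\sinh r,\qquad c=\cosh r,\qquad n=W+W^{-1}.$$
The following relations are elementary:
$$
\begin{gathered}
m\gamma=2\sqrt2,\qquad mU_2=2n,\qquad mU_1=2n+m-2c,\\
m''=m+2c,\qquad(m\Phi)'=m,\qquad m\Phi^2=m+n-2c.
\end{gathered}\tag{8.5}
$$
Both $z=W$ and $z=1/W$ solve $z''=z+2z(z-c)/m$. Adding these two equations gives
$$n''=n+\frac{2(n^2-2-nc)}m. \tag{8.6}$$

Multiply the first equation of (8.2) by $2\sqrt2\,q$ and integrate by parts twice. Then eliminate $p$ by means of the second equation. The result is
$$0=\int_0^\infty\Big[m\,\big(-q''+(U_1-E)q\big)\big(-q''+(U_2-E)q\big)-\frac{8q^2}m\Big]dr .$$
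Let $\Sigma=m(U_1+U_2-2E)=4n+(1-2E)m-2c$. We expand the product and use
$$-\int\Sigma qq''=\int\Big(\Sigma q'^2-\frac12\Sigma''q^2\Big).$$
By (8.5), the coefficient of $q^2$ becomes
$$
\begin{aligned}
&\frac{(2n+(1-E)m-2c)(2n-Em)-8}m-\frac{\Sigma''}2\\
&\qquad=\Big[\frac{4(n^2-2-nc)}m+2n-2n''\Big]+\Big(E^2-\frac12\Big)m+4E(c-n).
\end{aligned}
$$
The square bracket vanishes by (8.6). Thus
$$0=\int_0^\infty\Big[mq''^2+\big(4n+(1-2E)m-2c\big)q'^2+\Big(\big(E^2-\tfrac12\big)m+4E(c-n)\Big)q^2\Big]dr. \tag{8.7}$$

On the other hand, for any constant $d$, integration by parts and (8.5) give
$$
\begin{aligned}
\int m(q''+\Phi q'+dq)^2
&=\int\Big[mq''^2+\big(m\Phi^2-(m\Phi)'-2dm\big)q'^2+\big(d^2m+dm''-d(m\Phi)'\big)q^2\Big]\\
&=\int\Big[mq''^2+(n-2c-2dm)q'^2+(d^2m+2dc)q^2\Big].
\end{aligned}
$$
We choose $d=E-\frac12$ and compare with (8.7). This yields
$$0=\int_0^\infty\Big[m\big(q''+\Phi q'+(E-\tfrac12)q\big)^2+3nq'^2+\Big(\big(E-\tfrac34\big)m+(2E+1)c-4En\Big)q^2\Big]dr. \tag{8.8}$$

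It remains to check that the right hand side is positive definite. We have $n\ge2$, $m\ge r^2$ and $c\ge1+r^2/2$. Comparing Taylor series also gives
$$n\le1+\frac{\sinh r}r\le\frac{5+c}3 .$$
Since $E\ge3/4$, the coefficient of $q^2$ in (8.8) is at least
$$\Big(E-\frac34\Big)r^2+\Big(1+\frac{2E}3\Big)c-\frac{20E}3\ \ge\ \Big(\frac{4E}3-\frac14\Big)r^2+1-6E .$$
Since $q(0)=0$, the lowest odd level of the harmonic oscillator gives
$$\int_0^\infty(q'^2+k^2r^2q^2)\,dr\ge3k\int_0^\infty q^2\,dr\qquad\text{for }k>0.$$
We apply this with $6k^2=\frac{4E}3-\frac14$. Then (8.8) implies
$$0\ge\Big(3\sqrt{8E-\tfrac32}+1-6E\Big)\int_0^\infty q^2\,dr .$$
The factor in parentheses is concave in $E$. It equals $\sqrt{81/2}-7/2>0$ at $E=3/4$ and $\sqrt{261/2}-11>0$ at $E=2$, so it is positive on $[3/4,2]$. Therefore $q=0$, and then $p=0$ by (8.2).

This completes the proof of Proposition 1.3, and with it the proof of Theorem 1.1. ∎
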